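\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem*{Main}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}\def\P{\mathbb P}\def\A{\mathbb A}
\def\m{\mathfrak m}\def\p{\mathfrak p}\def\O{\mathcal O}
\def\disc{\operatorname{disc}}\def\Sing{\operatorname{Sing}}\def\ns{\mathrm{ns}}

\begin{document}
\title{Regular hypersurface sections of arithmetic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

A hypersurface section of a projective scheme is obtained from the generic one by giving values to its indeterminate coefficients. If the values are taken from an infinite field, the good properties of the generic section usually survive outside a proper algebraic subset. If the values must be integers, this principle breaks down for regularity. For instance, $\Z[u,T]/(T^2-u)$ is regular, but its specialization $\Z[T]/(T^2-\alpha)$ can be regular only when $\alpha$ is squarefree. In general one meets square divisors of a discriminant of large degree, and it is not clear that even one regular specialization exists.

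Over a field, the method of specialization goes back to Krull [Kr] and was applied to hyperplane sections by Seidenberg [Se]. Nhi and Trung [NT] extended it to modules over local rings. They showed that it preserves regularity in characteristic zero, and pointed out that this recovers Bertini theorems of Flenner [Fl]. Regular hypersurface sections are also known to exist over discrete valuation rings [JS], [GK] and over finite fields [P2].

For a regular projective scheme over $\Z$, Poonen [P2, Theorem 5.1] deduced from the $abc$ conjecture that the regular hypersurface sections have positive density. Bhargava, Shankar and Wang [BSW] proved this unconditionally for $\P^1_\Z$, with forms ordered by height. For arbitrary arithmetic varieties, Wang [W] excluded singular points over the primes below a bound depending on the degree. The existence of a section which is regular over all primes has remained open.

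We prove it here for threefolds with reduced fibres, and we obtain regular complete intersection surfaces in every dimension. Let $\Lambda=\Z[1/M]$, where $M\ge1$ is fixed; the case $\Lambda=\Z$ is included.

\begin{Main}
Let $X\subseteq\P^r_\Lambda$ be a regular closed subscheme of pure dimension $n+1\ge3$, flat over $\Lambda$ and with reduced fibres. Then there are forms $F_1,\ldots,F_{n-1}$ such that $X\cap V(F_1,\ldots,F_{n-1})$ is regular of pure dimension $2$ and flat over $\Lambda$. If $\dim X=3$, then $X$ has regular hypersurface sections of arbitrarily large degree.
\end{Main}

This applies to all smooth projective schemes and all regular semistable projective schemes over $\Lambda$ of these dimensions. No prime is removed and the ground ring is not extended.

The idea is to specialize within a family whose discriminant splits. On a threefold we use forms $z^m-\Phi(x_0,x_1)$, where $\Phi$ is a variable binary form. We choose $z$ so that its critical values along the members of the pencil $(x_0:x_1)$ are binary forms $s_j$ with rational coefficients. Large primes are then governed by the binary forms $s_j^m-\Phi$, to which the estimates of [BSW] apply. The descent to rational critical values is the first step of Belyi's algorithm [B], which was used in families by Bogomolov and Pantev [BP]. Rational critical points were used to split a discriminant by Kedlaya [Ke].

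Two obstacles have to be overcome. The first is that the pencil has base points. Our sections must avoid them in every fibre, so the descent must be carried out without denominators, even at the primes where base points collide. The second is that the resulting maps are inseparable at small primes. There we work modulo $p^2$, with a variant of Poonen's use of $p$-th powers [P2].

There are four sections. Section 1 gives integral versions of Belyi's descent. In Section 2 we use them to construct the pencil and the form $z$. In Section 3 we specialize $\Phi$ and prove the theorem for threefolds. Section 4 treats higher dimensions.

We write $X_p$ and $X_\Q$ for the fibres of $X$, and $\m_x$ for the maximal ideal at a point $x$. A form is regarded as a local function after division by a power of a nonvanishing coordinate. Densities in $\Z^s$ refer to growing cubes. Critical values are taken in characteristic zero, and $\infty$ is not counted among them.

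\section{Finite maps with rational critical values}

The following sieve lemma allows us to avoid conditions of codimension two at all primes at once.

\begin{Lemma} {\rm ([E]; see also [P1, Theorem 3.1])} Let $S$ be a finite set of primes and $W$ a closed subscheme of $\A^s_{\Z[1/S]}$ whose generic fibre has codimension at least $2$. Assume that $W(\F_p)\ne\F_p^s$ for all $p\notin S$. Then the points of $\Z^s$ which have prescribed residues modulo the primes of $S$, and which lie outside $W$ modulo every other prime, have positive density.
\end{Lemma}

We shall also use two facts of linear algebra. A linear system with rational coefficients is solvable in $\Z$ if it is solvable in every $\Z_p$. If a linear system over $\Q_p$ has independent equations, then every solution is close to a solution of any sufficiently near system.

Our first goal is a finite map $\P^1_\Z\to\P^1_\Z$ whose poles avoid a given divisor and whose critical values are rational or integral. We begin with the poles. For a binary form $g(u,v)$ we write $g(u)=g(u,1)$.

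\begin{Lemma} Let $\Delta\subset\P^1_\Z$ be a closed subset with finite fibres. There is a form $g\in\Z[u,v]$ of degree $n\ge3$, monic in $u$ and without zeros on $\Delta$, such that $g(u)$ is separable modulo $2$ and $3$, and $\gcd(g,g')$ has degree at most $1$ modulo every prime.
\end{Lemma}

\begin{proof} Choose a primitive squarefree form $\delta$, divisible by $v$, which vanishes on $\Delta$. Let $k=\deg\delta$. The scheme $V(\delta)$ is the spectrum of an order in a product of number fields, so its Picard group is finite. Take $n\ge2k+4$ such that $\O(n)$ is trivial on $V(\delta)$. Since $H^1(\P^1_\Z,\O(n-k))=0$, a generator lifts to a form $g_0$, and we may assume that $g_0(1,0)=1$. We look for $g=g_0+\delta b$, where $b$ is a form of degree $n-k$.

Let $W$ be the closed set of those $b$ for which $\deg\gcd(g,g')\ge2$. The roots of $g$ avoid $V(\delta)$. In characteristic zero, two given double roots therefore impose four independent conditions on $b$, and a given triple root imposes three. Hence $W_\Q$ has codimension at least $2$.

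Now let $b$ be random over $\F_p$. The square of a given monic irreducible polynomial of degree $e\le n/2$ divides $g$ with probability at most $p^{-\min(2e,n-k+1)}$. So $g$ has a multiple root with probability at most
$$\sum_{e\ge1}\frac{p^e}{e}\,p^{-2e}+2p^{n/2}p^{-(n-k+1)}\le\log2+\frac14<1.$$
Thus a separable $g$ exists modulo every prime, and Lemma 1.1 applies with $S=\{2,3\}$.
\end{proof}

Put $N=|\disc g|$. Then $N$ is prime to $6$, and $N>1$ by Minkowski's theorem because $n\ge3$. At a prime dividing $N$ two poles collide, which forces a nonintegral critical value. A monic integer polynomial cannot identify such a value with a conjugate which is integral at that prime. We therefore make all the conjugates equally large.

\begin{Definition} An algebraic number $\theta$ has {\it level} $j\ge1$ if $N^j\theta$ is an algebraic integer prime to $N$.
\end{Definition}

A monic polynomial of degree $d$ over $\Z$ sends numbers of level $j$ to numbers of level $jd$.

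\begin{Lemma} There is a form $f\in\Z[u,v]$ of degree $nN$, without common zeros with $g$ on $\P^1_\Z$, such that every critical value of $f/g^N$ is an algebraic integer or has level $N$.
\end{Lemma}

\begin{proof} For a scalar $a$ and a polynomial $E(u)$ put
$$h=u-a,\qquad P=hg+Ng',\qquad f=1+gE.$$
Then $P$ is monic of degree $n+1$. We shall find $a\in\Z$ and $E\in\Z[u]$ with $\deg E\le2n+1$ such that
\begin{equation}\label{star} f'+hf\equiv0\pmod P.\end{equation}

Let $p\mid N$. Modulo $p$, the polynomial $g$ has one double root and its other roots are simple. Work first over $\F_p$, with $a$ equal to the double root, so that $P=hg$. Consider the linear map
$$L(E)=(gE)'+hgE\bmod P.$$
It is injective on the polynomials of degree $<n$. Indeed, suppose that $L(E)=0$. Then $E$ vanishes at the simple roots of $g$. If $gE=c_2h^2+c_3h^3+\cdots$, then $L(E)\equiv2c_2h+3c_3h^2$ modulo $h^3$. Since $p>3$, we get $h^2\mid E$. Hence $g\mid E$ and $E=0$.

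By counting dimensions, the image of $L$ consists of all classes vanishing at $a$. It contains $-h$, so \eqref{star} has a solution modulo $p$ with $\deg E<n$. Write $f'+hf=PQ+R$ by division with remainder. Differentiating with respect to $a$ and putting $u=a$, we obtain $(\partial R/\partial a)(a)=-1$ modulo $p$. Thus the Jacobian matrix of the $n+1$ coefficients of $R$ with respect to $a$ and the $n$ coefficients of $E$ is invertible. Hensel's lemma gives a solution $(a_p,E_p)$ over $\Z_p$.

We claim that for every solution over $\Z_p$ with $a\equiv a_p\pmod p$,
\begin{equation}\label{depth} |g(\delta)|_p=|N|_p\quad\text{for all roots $\delta$ of $P$.}\end{equation}
Let $b\in\Z_p$ be the root of $g'$ congruent to $a$, and write $g'=(u-b)\nu$. Then $\nu$ is prime to $g$ modulo $p$. So $(g,g')=(g(b),u-b)$ in $\Z_p[u]$, and $|g(b)|_p=|N|_p$. By \eqref{star} we have $h\in(g,g')$, whence $|a-b|_p\le|N|_p$. A root $\delta$ of $P$ reduces to a root of $g$ and satisfies
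$$(\delta-a)g(\delta)=-N(\delta-b)\nu(\delta).$$
If $|\delta-b|_p>|N|_p$, then $|\delta-a|_p=|\delta-b|_p$, which gives \eqref{depth}. Otherwise \eqref{depth} follows from $g(\delta)\equiv g(b)$ modulo $(\delta-b)^2$.

In particular, $g$ and $P$ are coprime over $\Q_p$. So the products $gE$ with $\deg E\le2n+1$ represent all classes modulo $P^2$, and $L$ maps these $E$ onto $\Q_p[u]/(P)$. It follows that \eqref{star} has a solution $E\in\Z_p[u]$ of degree $\le2n+1$ for every $a$ close to $a_p$. Choose $a\in\Z$ close to $a_p$ for all $p\mid N$. If $p\nmid N$, then $(g,P)=(g,Ng')$ is the unit ideal of $\Z_p[u]$, and we solve \eqref{star} by making $P^2$ divide $f$. Since \eqref{star} is linear in $E$, it has a solution over $\Z$.

We have $\deg f\le3n+1<nN$. Regard $f$ as a form of degree $nN$. It has no common zero with $g$, and $f/g^N$ takes the value $0$ at $u=\infty$. From $f'+hf=PQ$ we get
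$$f'g-Ng'f=P\cdot\big(g(Q-E)-1\big).$$
Let $\delta$ be a root of the second factor. At a finite place where $\delta$ is integral, $g(\delta)$ is a unit. At any other finite place, $|f(\delta)|\le|\delta|^{nN}=|g(\delta)|^N$. Hence $f(\delta)/g(\delta)^N$ is an algebraic integer. If $\delta$ is a root of $P$, then $g(\delta)$ is a unit away from $N$, and \eqref{depth} shows that $f(\delta)/g(\delta)^N$ has level $N$.
\end{proof}

\begin{Lemma} Let $\Theta$ be a finite Galois-stable set of numbers of the same level. There is a nonconstant monic $r\in\Z[z]$ such that $r(\Theta)\subset\Q$ and every critical value of $r$ is rational or an algebraic integer.
\end{Lemma}

\begin{proof} We use induction on $k=\#\Theta$, the case $k\le1$ being trivial. Let $\varepsilon$ be a power of $N$ with $|\varepsilon|_p\le1/(4k^2)$ for all $p\mid N$. A power map has no critical value other than $0$. After applying one, we may assume that the elements of $\Theta$ have the form $c(1+\varepsilon\xi)$, where $c=N^{-j}$ and the $\xi$ are algebraic integers. If this lowers $k$, we are done by induction. Otherwise let $q\in\Z[\xi]$ be the monic polynomial of degree $k$ with these roots. Put $d=(2k)!\,N^{jk}$.

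For $Q\in\Q[\xi]$ of degree $<k$, take a primitive of $\big((1+\varepsilon\xi)^{d-k}-1\big)Q$, reduce it modulo $q$, and let $T(Q)$ be the derivative of the remainder. For $p\mid N$, the operator $T$ has norm at most
$$\max_{l\ge1}\,(k+l)|\varepsilon|_p^l\le\frac1{2k}$$
with respect to the $p$-adic Gauss norm. Hence the equation $E+T(q'/k+E)=0$ has a unique solution $E\in\Q[\xi]$ of degree $\le k-2$, and $E$ has norm at most $1$. Put $Q=q'/k+E$. It is monic of degree $k-1$, and its roots have absolute value at most $k$ at the places dividing $N$. By construction, the primitives of $(1+\varepsilon\xi)^{d-k}Q$ are constant modulo $q$.

We return to the variable $z=c(1+\varepsilon\xi)$. We have found a monic polynomial $b_0=\sum_{i<k}\beta_iz^{k-1-i}\in\Q[z]$, whose roots have absolute value $|c|_p$ for all $p\mid N$, such that
$$r_0=d\int_0^z s^{d-k}b_0(s)\,ds=\sum_{i<k}\frac{d}{d-i}\,\beta_iz^{d-i}$$
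is constant on $\Theta$. Since $|\beta_i|_p\le|c|_p^i$, the choice of $d$ gives $r_0\in\Z_p[z]$ for $p\mid N$.

Choose a monic $b\in\Z[1/N][z]$ of degree $k-1$ which is very close to $b_0$ at all $p\mid N$. Its roots have level $j$. We look for $r,H\in\Z[z]$, with $r$ monic of degree $d$, such that
$$r\ \text{is constant on }\Theta,\qquad r'=d\,bH.$$This is a linear system with rational coefficients, so it suffices to solve it over each $\Z_p$.

Let $p\mid N$. By Hermite interpolation, the $2k-2$ conditions that $r$ be constant on $\Theta$ and that $b_0$ divide $r'$ are independent, because $d>3k$. Therefore, if $b$ is close enough to $b_0$, there is a solution close to $(r_0,z^{d-k})$, and it is $p$-integral.

Let $p\nmid N$. Let $s$ be $b\prod_{\theta\in\Theta}(z-\theta)$ or $z$ times this polynomial, chosen so that $\deg s\in\{2k-1,2k\}$ is prime to $p$. Then $r=s^{d/\deg s}$ gives a solution over $\Z_p$.

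Thus $r$ exists. Since $H$ is monic, the critical values of $r$ are algebraic integers, except for its values at the roots of $b$. These form a Galois-stable set $\Theta'$ of at most $k-1$ numbers of level $jd$. We finish by composing $r$ with the polynomial given by the induction hypothesis for $\Theta'$.
\end{proof}

\begin{Theorem} Let $\Delta\subset\P^1_\Z$ be a closed subset with finite fibres. There are forms $g,f\in\Z[u,v]$ of positive degrees $n,nw$, without common zeros on $\P^1_\Z$, such that

{\rm (i)} $g$ is squarefree, has no zeros on $\Delta$, and $g(u)$ has a simple root in $\overline{\F}_p$ for every $p$,

{\rm (ii)} every critical value of $f/g^w$ is rational or an algebraic integer.
\end{Theorem}

\begin{proof} The form $g$ of Lemma 1.2 satisfies (i). Let $\Theta$ be the set of nonintegral critical values of the function of Lemma 1.3, and compose this function with the polynomial $r$ of Lemma 1.4. Since $r$ is monic, the new numerator is congruent to a power of the old one modulo $g$.
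\end{proof}

Next we treat integral critical values which depend on parameters. Let $A=\Lambda[x_0,x_1]$, and grade $A[y]$ by giving $y$ a positive weight.

\begin{Proposition} Let $q\in A[y]$ be homogeneous and monic of degree $k$ in $y$. Let $\mu\ge2$ be a multiple of $k!$. There are a homogeneous monic $\Psi\in A[y]$ and forms $s_1,\ldots,s_J\in\Q[x_0,x_1]$ of the same weight as $\Psi$ such that

{\rm (i)} $q\cdot\partial\Psi/\partial y$ divides a power of $\prod_j(\Psi-s_j)$ in $\Q[x_0,x_1,y]$,

{\rm (ii)} $\Psi\equiv(yq^\mu)^a\pmod\mu$ for some $a\ge1$.
\end{Proposition}

\begin{proof} Let $\overline A$ be the integral closure of $A$ in an algebraic closure of $K=\Q(x_0,x_1)$. Call an element homogeneous of weight $w$ if it is a root of a monic polynomial over $\Q[x_0,x_1]$ which is homogeneous when $y$ has weight $w$. Its minimal polynomial is then homogeneous too, and if it lies in $K$, it is a form of degree $w$. Roots, critical points and values of homogeneous polynomials at such elements are homogeneous. So for (i) we must send the roots of $q$ and the critical points of $\Psi$ into $K$.

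Put $n=1+\mu k$, $q_*(y)=n^kq(y/n)$ and $r=yq_*^\mu$. Then $q_*\equiv q\pmod\mu$ and
$$r'=q_*^{\mu-1}(q_*+\mu yq_*').$$
The last factor has leading coefficient $n$, and its other coefficients are divisible by $n$. Its roots $\eta$ therefore lie in $\overline A$, and $q_*(\eta)=-\mu\eta q_*'(\eta)\in\mu\overline A$. We also have $q_*(\theta)\in\mu\overline A$ for every root $\theta$ of $q$. Hence the critical values of $r$ and its values at the roots of $q$ form a finite set $\Theta\subset\mu^2\overline A$, whose elements have degree $\le k$ over $K$.

Suppose that the largest degree occurring in $\Theta$ is $j\ge2$. Let $\rho$ be the minimal polynomial of an element of that degree. Then $\rho(y)=\mu^{2j}\rho_0(y/\mu^2)$ with $\rho_0\in A[y]$ monic. So $\rho\equiv y^j\pmod\mu$ and $\rho(\mu\overline A)\subseteq\mu^2\overline A$. The roots of $\rho_0'$ lie in $j^{-1}\overline A$ and $j\mid\mu$, so the critical points of $\rho$ lie in $\mu\overline A$. Consequently, the union of $\rho(\Theta)$ and the set of critical values of $\rho$ is again contained in $\mu^2\overline A$. It has no element of degree $>j$ and fewer elements of degree $j$ than $\Theta$.

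After finitely many such steps the set lies in $K$. We take for $\Psi$ the composite of $r$ and the polynomials $\rho$ that were used.
\end{proof}

\section{Pencils on arithmetic threefolds}

For the later reduction from higher dimensions we need to allow schemes which are not regular.

\begin{Definition} A closed subscheme $X\subseteq\P^r_\Lambda$ is {\it admissible of relative dimension} $n$ if it is flat over $\Lambda$, its fibres are generically reduced of pure dimension $n$, and $X_\Q$ is smooth. A form $F$ is {\it transversal} to a scheme at a closed point $x$ if $F\notin\m_x^2$.
\end{Definition}

Transversality holds in particular if $F(x)\ne0$. A form which is transversal at $x$ to a subscheme through $x$ is transversal to the whole scheme at $x$. If $X$ is regular at $x$ and $F$ vanishes at $x$, transversality means that $X\cap V(F)$ is regular of codimension one there.

In this section and the next, $X$ is admissible of relative dimension $2$ and $Z$ is a finite set of closed points of $X$. Let $X^{\ns}$ be the set where $X$ is not smooth over $\Lambda$. It lies over finitely many primes and has dimension at most $1$. By a curve we mean an integral closed curve in a fibre.

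We use Noether normalization over $\Z$ [CMPT], [GLL], [BE]: if all fibres of a closed subscheme of $\P^r_\Z$ have dimension $n$, then there are $n+1$ forms of the same positive degree without common zeros on it.

\begin{Lemma} There are forms $c,u,v$ of the same degree which define a finite map $\pi\colon X\to\P^2_\Lambda$ with the following properties, where $R$ denotes the set where $\pi$ is not \'etale:

{\rm (i)} $R\cap V(c)$ has finite fibres over $\Lambda$,

{\rm (ii)} $c$ has no zeros on $Z$,

{\rm (iii)} on every curve in $X^{\ns}$, $u/v$ is a rational function with nonzero differential.
\end{Lemma}

\begin{proof} Choose forms $L_0,L_1,L_2$ of the same degree without common zeros on $X$. Raise them to a large power and add to the first one a suitable element of the ideal generated by the original $L_1,L_2$. In this way we may assume that $L_0$ has no zeros on $Z$ and vanishes on no curve in $X^{\ns}$. The map $(L_0:L_1:L_2)$ is finite, and it is \'etale where $\beta(L_0,L_1,L_2)\ne0$, for some nonzero integer form $\beta$.

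Let $S$ consist of the primes dividing $M$ or the content of $\beta$, the primes $\le\deg\beta+2$, and the primes below $X^{\ns}\cup Z$. Let $d$ be a large power of their product. We shall take
$$v=L_0^d,\qquad u=L_2^d+\alpha_1L_0G_2,\qquad c=L_1^d+\alpha_1L_0G_1+\alpha_2v+\alpha_3u,$$
where $G_1,G_2$ have the degree of $L_0^{d-1}$. These forms have no common zeros for any value of $\alpha=(\alpha_1,\alpha_2,\alpha_3)$.

First we choose $G_1,G_2$ modulo each $p\in S$ not dividing $M$. Let $U$ be the affine open set $L_0\ne0$ of $X_p$. By prescribing first-order jets at finitely many points, we find $g_1,g_2\in\O(U)$ such that $dg_1\wedge dg_2$ is nonzero on each component of $U$, and $dg_2$ is nonzero on each curve in $X^{\ns}_p$. Let $C$ be the closed subset of $U$ where $U$ is singular or $dg_1\wedge dg_2$ vanishes. Then $\dim C\le1$.

Fix a finite set of closed points of $U$ containing $Z\cap X_p$ and meeting each component of $C$. By adding a $p$-th power to $g_1$ we can make $(L_1/L_0)^d+g_1$ nonzero on this set. Finitely many $p$-th powers suffice for all $d$. So for large $d$ we can write $g_i=G_i/L_0^{d-1}$. Since $p\mid d$, for $\alpha=(1,0,0)$ we have $d(c/v)=dg_1$ and $d(u/v)=dg_2$. Moreover, $X_p\cap V(c,L_0)$ is finite. Thus (i), (ii) and (iii) hold on $X_p$. Lift $G_1,G_2$ to $\Z$ by the Chinese remainder theorem.

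Let $W\subset\A^3_{\Z[1/S]}$ be the set of those $\alpha$ for which the corresponding fibre of $R\cap V(c)$ has positive dimension. It is closed because $X$ is projective. In characteristic zero and for fixed $\alpha_1$, the set $R$ has dimension $\le1$ and does not depend on $\alpha_2,\alpha_3$. Its image in the plane contains only finitely many lines, so only finitely many pairs $(\alpha_2,\alpha_3)$ lie in $W$. Hence $W_\Q$ has codimension at least $2$.

For $p\notin S$ take $\alpha=(0,\lambda,0)$. Then $R$ is contained in the zero set of $L_0L_1L_2\,\beta(L_0,L_1,L_2)$, and $V(c)$ is the preimage of the lines $L_1=\zeta L_0$ with $\zeta^d=-\lambda$. Since $p>\deg\beta+1$, there is $\lambda\in\F_p^\times$ such that none of these lines lies in $V(\beta)$. So $W(\F_p)\ne\F_p^3$. Lemma 1.1 now gives the required $\alpha$, congruent to $(1,0,0)$ modulo the primes of $S$.
\end{proof}

\begin{Proposition} There are forms $x_0,x_1$ of some degree $e$, a form $z$ of some degree $ew$, and binary forms $s_1,\ldots,s_J$ of degree $w$ over $\Q$ with the following properties, where $B=X\cap V(x_0,x_1)$ and $t=x_1/x_0$.

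{\rm (i)} $z$ has no zeros on $B$, and $B$ meets each component of each fibre of $X$.

{\rm (ii)} $z$ vanishes on $X^{\ns}\cup Z$.

{\rm (iii)} $t$ has nonzero differential on each component of each fibre of $X$ and on each curve in $X^{\ns}$.

{\rm (iv)} There is a finite set $S$ of primes such that the following holds for all $p\notin S$, all $m$ prime to $p$ and all integer binary forms $\Phi$ of degree $mw$. The form $z^m-\Phi(x_0,x_1)$ is transversal to $X$ at every closed point of $X_p$ at which $\prod_j(z-s_j(x_0,x_1))\ne0$.
\end{Proposition}

\begin{proof} Take $c,u,v$ from Lemma 2.1. Note that $X^{\ns}\subseteq R$, so $c$ vanishes on no curve in $X^{\ns}$. Choose a closed subset $\Delta\subset\P^1_\Z$ with finite fibres which contains the image of $R\cap V(c)$ under $(u:v)$. For each curve in $X^{\ns}$, consider the separable map $u/v$ from its normalization to $\P^1_{\F_p}$. Add to $\Delta$ the branch points of this map and the images of the zeros of $cv$. Let $g,f$ be given by Theorem 1.5, of degrees $n,nw_0$, and put
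$$x_0=c^n,\qquad x_1=g(u,v),\qquad y=f(u,v).$$
Then $y$ has no zeros on $B$, and $B$ is disjoint from $R\cup Z$. So the homogeneous coordinate ring of $R\cup Z$ is finite over $\Lambda[x_0,x_1]$. Hence some homogeneous monic $q\in\Lambda[x_0,x_1][y]$ vanishes on $R\cup Z$. Multiply $q$ by $\prod(y-\kappa x_1^{w_0})$, where $\kappa$ runs through $0$ and the integral critical values of $f/g^{w_0}$.

Apply Proposition 1.6, with $\mu$ divisible by the primes below $X^{\ns}\cup Z$, and put $z=\Psi(x_0,x_1,y)$. Add to the list of the $s_j$ the form $0$ and the forms $\Psi(x_0,x_1,\kappa x_1^{w_0})$ for the rational critical values $\kappa$.

Since $\Psi$ is monic, $z$ has no zeros on $B$. Each component of a fibre is mapped by $\pi$ onto the plane, so it meets $B$. This proves (i). Property (ii) follows from Proposition 1.6 (ii).

Modulo $p$, the form $g$ has a simple root, which lies outside $\Delta$. So $t=g(u,v)/c^n$ has a simple zero along a line of the plane. By Lemma 2.1 (i), $\pi$ is generically \'etale on each component of $X_p$, whence $dt\ne0$ there. By the choice of $\Delta$, the function $t=g(u/v)(v/c)^n$ also has a simple zero on the normalization of each curve in $X^{\ns}$. This proves (iii).

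The derivation $\partial=g_u\,\partial/\partial v-g_v\,\partial/\partial u$ of $\Lambda[c,u,v]$ kills $x_0$ and $x_1$. Therefore
$$\partial(z^m-\Phi)=mz^{m-1}\,\Psi_y\,\partial f.$$
If $p\nmid m$, it follows that $z^m-\Phi$ is transversal to $X$ at the closed points of $X_p$ outside
$$\Gamma=R\cup V(z\,\Psi_y\,\partial f).$$
Consider a geometric point of $X_\Q$ at which $\partial f=0$. Either $u=v=0$, or $(u:v)$ is a critical point of $f/g^{w_0}$. In the second case $g(u,v)\ne0$, because $g$ is squarefree and prime to $f$. In both cases $y=\kappa x_1^{w_0}$ for one of the above $\kappa$. Together with Proposition 1.6 (i), this shows that $\prod_j(z-s_j)$ vanishes on $\Gamma_\Q$. It then vanishes on $\Gamma_p$ for all but finitely many $p$, which proves (iv).
\end{proof}

\section{Specializations which preserve regularity}

We keep the data of Proposition 2.2 and consider the forms
$$F=z^m-\Phi(x_0,x_1),\qquad \deg\Phi=D=mw.$$
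We also write $t$ for the map $(x_0:x_1)\colon X\setminus B\to\P^1_\Lambda$. Transversality of $F$ at the points of $X_p$ depends only on $\Phi$ modulo $p^2$. We first show that it can be achieved at any single prime.

\begin{Lemma} Let $p\nmid M$. For every sufficiently large multiple $m$ of $p$, there is a form $\Phi$ such that $F$ is transversal to $X$ at all closed points of $X_p$ and has no zeros on $Z\cap X_p$.
\end{Lemma}

\begin{proof} Call a closed point $x\in X_p$ with $x_0\ne0$ critical if $dt$ vanishes in $\Omega_{X_p}\otimes k(x)$. By Proposition 2.2 (iii), the critical points lie in a closed set of dimension $\le1$, and only finitely many of them lie in $X^{\ns}$. So there are a finite union $C$ of curves, on each of which $t$ is nonconstant, and a finite set $T$ of closed points of $\P^1_{\F_p}$, such that every critical point $x$ with $t(x)\notin T$ lies in $C\setminus X^{\ns}$. Let $K$ bound the number of points of $C\setminus B$ in a fibre of $t$. Enlarge $T$ so that it contains $\infty$ and $t(Z\cap X_p)$, and so that
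$$K\sum_{\tau\notin T}p^{-2\deg\tau}<\frac12.$$
None of these data depends on $m$.

Let $U$ be a binary form whose reduction defines $T\setminus\{\infty\}$. Put
$$\Phi=x_0^lx_1U^p+H^p+pV,\qquad l=D-1-p\deg U\ge2.$$
Here $H$ and $V$ are forms of degrees $D/p$ and $D$, with fixed nonzero values at the points of $T$. Subject to this, we choose them modulo $p$ independently and uniformly at random. Put $D'=D/p-\deg U$. At a point $\tau\notin T$, each of them takes a given value with probability at most $p^{-\min(\deg\tau,D')}$.

Let $x\in X_p$ be a closed point with $F(x)=0$. Then $x\notin B$. Put $\tau=t(x)$ and $G=z^{m/p}$.

Suppose that $\tau\in T$. Then $\Phi(x)\ne0$, so $z(x)\ne0$ and $x\notin X^{\ns}\cup Z$. Hence $p\notin\m_x^2$. The term $x_0^lx_1U^p$ lies in $\m_x^2$. From $F(x)=0$ we get $G-H\in\m_x$, and so $G^p-H^p\in p\m_x+\m_x^p\subseteq\m_x^2$. Thus $F\equiv-pV\not\equiv0$ modulo $\m_x^2$. We have also shown that $F$ has no zeros on $Z\cap X_p$.

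Suppose that $\tau\notin T$ and $x$ is not critical. On $X_p$ we have $d(F/x_0^D)=-U(1,t)^p\,dt$, which is nonzero at $x$. So $F$ is transversal at $x$.

It remains to consider the points $x\in C\setminus(B\cup X^{\ns})$ with $\tau\notin T$. The condition $F(x)=0$ determines $H(\tau)$. Once $H$ is given, the condition $F\in\m_x^2$ determines $V(\tau)$, because $p\notin\m_x^2$. So the probability of a failure with $\deg\tau\le D'$ is less than $1/2$. For each curve in $C$ there is at most one $H$ for which $F$ vanishes on the whole curve. For all other $H$, the form $F$ has at most $eD\deg C$ zeros on $C$ by B\'ezout's theorem. The total probability of a failure is therefore at most
$$\frac12+(1+eD)\,p^{-D'}\deg C,$$
which is less than $1$ for large $m$.
\end{proof}

For the large primes we use [BSW, Theorem 5]. Taking its parameter equal to the square root of the height bound gives the following statement, where the height of a form is the largest absolute value of its coefficients.

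\medskip
\noindent $(*)$ {\it Let $D\ge3$. The number of integer binary forms of degree $D$ and height $<H$ whose discriminant is divisible by $p^2$ for some prime $p>\sqrt H$ is $o(H^{D+1})$.}
\medskip

\begin{Lemma} Let $\rho$ be a squarefree integer binary form and $J\ge1$. There is a finite set of primes $S_0$, depending only on $\rho$ and $J$, with the following property. Let $S\supseteq S_0$ be finite, and let $\sigma_1,\ldots,\sigma_J$ be binary forms over $\Z[1/S]$ of degree $D\ge\max(3,\deg\rho)$. Prescribe a class modulo $p^2$ for each $p\in S$. Then, for a set of integer forms $\Phi$ of positive density in these classes, every $\sigma_j-\Phi$ is transversal to $\P^1_\Z$ and to $V(\rho)$ at all their closed points over the primes outside $S$.
\end{Lemma}

\begin{proof} Choose $S_0$ so that it contains all primes $\le J(3+\deg\rho)$ and $V(\rho)$ is \'etale over $\Z[1/S_0]$. Then $V(\rho)$ becomes a disjoint union of spectra of rings $\O_K[1/S_0]$. Each is given by a pair $\xi\in\O_K^2$, and after enlarging $S_0$ we may assume that $\xi$ generates the unit ideal of $\O_K[1/S_0]$.

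Call a prime $p\notin S$ bad for a form $f$ of degree $D$ if $p^2\mid\disc f$, or if $f(\xi)\in\p^2$ for some $\xi$ and some $\p\mid p$. This depends only on $f$ modulo $p^2$. If $p$ is not bad, then $f$ has the required transversality over $p$. This is clear for $V(\rho)$. If $f\in\m_\tau^2$ at a point $\tau$ of $\P^1_\Z$ over $p$, we can move $\tau$ to $(1:0)$ over an unramified extension of $\Z_p$. Then $f=a_0x_0^D+a_1x_0^{D-1}x_1+\cdots$ with $p^2\mid a_0$ and $p\mid a_1$. The discriminant lies in the ideal $(a_0,a_1^2)$, so $p$ is bad.

A random form over $\F_p$ has zero discriminant with probability at most $\sum_\tau p^{-2\deg\tau}\le3/p$. It has a zero on $V(\rho)$ with probability at most $(\deg\rho)/p$. By the choice of $S_0$, for each $p\notin S$ there is therefore a form $\Phi$ such that $p$ is bad for no $\sigma_j-\Phi$.

From now on $D$ is fixed. The proportion of forms modulo $p^2$ for which $p$ is bad is $O(p^{-2})$. For the discriminant this holds because it is a squarefree polynomial, so that its zero set is smooth outside codimension two. For $f(\xi)$ it holds because the image of the forms in $\O_K/\p^2$ has at least $p^2$ elements. Hence there is a constant $\delta>0$ such that, for every $P$, the forms $\Phi$ in the prescribed classes for which no prime $\le P$ is bad for any $\sigma_j-\Phi$ have density at least $\delta$.

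Multiplying by a fixed integer supported on $S$ turns each $\sigma_j-\Phi$ into an integer form. So it suffices to prove that the integer forms $f$ with a bad prime $p>P$ have upper density $O(1/P)$. We count those of height $<H$.

If $P<p\le\sqrt H$, then counting residue classes gives $O(H^{D+1}/p^2)$ forms with $p^2\mid\disc f$. The primes $p>\sqrt H$ contribute $o(H^{D+1})$ by $(*)$.

Let $k=[K:\Q]$. The linear map $f\mapsto f(\xi)$ has rank $k$. So each of its fibres contains $O(H^{D+1-k})$ forms of height $<H$, and all conjugates of $f(\xi)$ are $O(H)$. A nonzero element of $\p^2$ has a conjugate of absolute value at least $(N\p)^{2/k}$. By a packing argument, the number of nonzero elements of $\p^2$ of size $O(H)$ is $O(H^k/(N\p)^2)$, uniformly in $\p$. Summing over the $\p$ above primes $p>P$, and adding the fibre over $0$, we get $O(H^{D+1}/P)+O(H^D)$ forms. This proves the bound.
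\end{proof}

\begin{Theorem} Let $X\subseteq\P^r_\Lambda$ be admissible of relative dimension $2$, and let $Z$ be a finite set of closed points of $X$. There are forms $F$ of arbitrarily large degree which are transversal to $X$ at every closed point, have no zeros on $Z$, and vanish on no component of any fibre of $X$.
\end{Theorem}

\begin{proof} Let $S$ be a nonempty finite set of primes containing those of Proposition 2.2 (iv), the divisors of $M$ and the denominators of the $s_j$. Over $\Z[1/S]$, let $\Gamma_j$ be the reduced subscheme of $X$ on which $z=s_j(x_0,x_1)$. It is disjoint from $B$, so $t\colon\Gamma_j\to\P^1$ is finite. Choose a squarefree integer form $\rho$ such that the generic fibres of all these maps are \'etale over $\P^1_\Q\setminus V(\rho)$. Let $\Gamma_j'$ be the reduced preimage of $V(\rho)$ in $\Gamma_j$.

After enlarging $S$ we may assume that $\Gamma_j$ is \'etale over the complement of $V(\rho)$, and that $\Gamma_j'$ and $V(\rho)$ are \'etale over $\Z[1/S]$. Then $\Gamma_j'\to V(\rho)$ is \'etale. We may also assume that $S$ contains the set $S_0$ of Lemma 3.2.

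Up to this point $m$ has played no role. Now let $m$ be a large power of the product of the primes in $S$. For each $p\in S$ not dividing $M$, prescribe $\Phi$ modulo $p^2$ as in Lemma 3.1. Choose $\Phi$ by Lemma 3.2, with $\sigma_j=s_j^m$, and put $F=z^m-\Phi(x_0,x_1)$. If we have included in $S$ the primes below $Z$, as we may, then $F$ has no zeros on $Z$. It is transversal to $X$ over the primes of $S$.

Let $x$ be a closed point over $p\notin S$. Then $p\nmid m$. If $x$ lies on no $\Gamma_j$, then $F$ is transversal at $x$ by Proposition 2.2 (iv). Suppose that $x\in\Gamma_j$. The restriction of $F$ to $\Gamma_j$ is the pullback of $s_j^m-\Phi$, and \'etale pullback preserves transversality. Hence $F$ is transversal to $\Gamma_j$ at $x$ if $t(x)\notin V(\rho)$, and to $\Gamma_j'$ at $x$ otherwise. In both cases it is transversal to $X$.

Finally, $F$ has no zeros on $B$, which meets each component of each fibre.
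\end{proof}

\begin{Corollary} Let $X\subseteq\P^r_\Lambda$ be admissible of relative dimension $2$ and regular outside finitely many closed points. Then $X$ has hypersurface sections of arbitrarily large degree which are regular of pure dimension $2$ and flat over $\Lambda$.
\end{Corollary}

\begin{proof} Apply Theorem 3.3 with $Z$ the set of singular points. The section is regular at its closed points, hence regular. Its components have dimension $2$ and its fibres have dimension $1$, so it is flat.
\end{proof}

\section{Complete intersections in higher dimensions}

Corollary 3.4 tolerates isolated singular points. We now show that an arithmetic variety can be cut down to a threefold without creating any worse singularities. The argument is a variant of the sieve in [P2]; compare also [W].

For a smooth scheme $Y$ over a field, let $\Sing_Y(F)$ be the closed set where $F$ and $dF$ vanish. We shall use the following consequence of [P2, Lemma 2.6]: if $Y$ is a fixed smooth quasi-projective scheme of pure dimension over $\F_p$, then the proportion of forms $F$ of degree $d$ for which $\Sing_Y(F)$ is infinite tends to $0$ as $d\to\infty$. We also need a statement which is uniform in $p$.

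\begin{Lemma} Let $X\subseteq\P^r_\Lambda$ be admissible of relative dimension $n$. There are $p_0$ and $d_0$ such that for all $p\ge p_0$ and $d\ge d_0$, the fibre $X_p$ is smooth and $\Sing_{X_p}(F)$ is finite for some form $F$ of degree $d$ over $\F_p$.
\end{Lemma}

\begin{proof} By Bertini's theorem over $\Q$, there are linear forms $L_1,\ldots,L_n$ such that, for all large $p$, the schemes $Y_j=X_p\cap V(L_{j+1},\ldots,L_n)$ are smooth of pure dimension $j$. Their degree $\delta$ does not depend on $p$. Let $\varepsilon_j$ be the probability that $\Sing_{Y_j}(F)$ is infinite for a random $F$ of degree $d$. Then $\varepsilon_0=0$. For $j\ge1$, an infinite set $\Sing_{Y_j}(F)$ contains a closed point $x$ of $Y_{j-1}$. Put $e=\deg x$.

If $e\le d/(n+1)$, the forms of degree $d$ map onto $\O_{Y_j,x}/\m_x^2$. So $x\in\Sing_{Y_j}(F)$ with probability $p^{-(j+1)e}$. There are at most $2\delta p^{(j-1)e}$ points of degree $e$ on $Y_{j-1}$. Hence these points contribute at most $2\delta/(p^2-1)$.

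For the other points write $F=F_0+L_jG$, with $F_0$ and $G$ independent and random. With probability $1-\varepsilon_{j-1}$, the set $\Sing_{Y_{j-1}}(F_0)$ is finite. By the Jacobian criterion and B\'ezout's theorem it then has at most $Cd^n$ points, where $C$ is independent of $p$ and $d$. The point $x$ must be one of them. Since $L_j\notin\m_x^2$ on $Y_j$, the condition $x\in\Sing_{Y_j}(F)$ determines $G(x)$. This has probability at most $p^{-\min(e,d)}\le2^{-d/(n+1)}$. Therefore
$$\varepsilon_j\le\varepsilon_{j-1}+\frac{2\delta}{p^2-1}+Cd^n\,2^{-d/(n+1)},$$
and $\varepsilon_n<1$ when $p$ and $d$ are large.
\end{proof}

\begin{Proposition} Let $X\subseteq\P^r_\Lambda$ be admissible of relative dimension $n\ge3$, Cohen--Macaulay, and regular outside finitely many closed points. Then $X$ has a hypersurface section with the same properties and of relative dimension $n-1$.
\end{Proposition}

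\begin{proof} Let $S$ consist of the divisors of $M$ and the primes below the bound $p_0$ of Lemma 4.1. For $p\in S$ not dividing $M$, partition $X_p$ into finitely many smooth locally closed subschemes of pure dimension, one of which is the smooth locus. For large $d$, we can prescribe a form $F$ of degree $d$ modulo $p$ such that $\Sing_Y(F)$ is finite for each of these subschemes $Y$.

Over $\Z[1/S]$, let $W$ be the closed set of forms of degree $d$ whose singular set on the corresponding fibre of $X$ has positive dimension. Such a form is singular at some point of a fixed hyperplane section. This point varies in dimension $n-1$ and imposes $n+1$ conditions, so $W_\Q$ has codimension at least $2$. By Lemmas 4.1 and 1.1, the integer forms with the prescribed residues which avoid $W$ at all other primes have positive density. They are thus Zariski dense, and we can choose one, $F$, for which $\Sing_{X_\Q}(F)$ is empty.

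Put $X'=X\cap V(F)$. The form $F$ vanishes on no component of a fibre, so $X'$ is Cohen--Macaulay and flat over $\Lambda$, with fibres of pure dimension $n-1$. It is smooth over all but finitely many primes. In each of the remaining fibres, $F$ is transversal to $X$ outside a finite set. So $X'$ is regular outside finitely many closed points. Moreover, $F$ vanishes on no positive-dimensional component of $X^{\ns}$, and $(X')^{\ns}$ is contained in the union of $X^{\ns}\cap V(F)$ and a finite set. Hence $\dim(X')^{\ns}\le n-2$, and the fibres of $X'$ are generically reduced.
\end{proof}

\begin{Theorem} Let $X\subseteq\P^r_\Lambda$ be a regular closed subscheme of pure dimension $n+1\ge3$, flat over $\Lambda$ and with reduced fibres. Then there are forms $F_1,\ldots,F_{n-1}$, with $\deg F_{n-1}$ arbitrarily large, such that $X\cap V(F_1,\ldots,F_{n-1})$ is regular of pure dimension $2$ and flat over $\Lambda$.
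\end{Theorem}

\begin{proof} The scheme $X$ is admissible of relative dimension $n$ and Cohen--Macaulay. Apply Proposition 4.2 $n-2$ times and then Corollary 3.4.
\end{proof}

\noindent{\it Remark.} Three parts of Poonen's problem are not settled here. Our forms have positive density only in the family $z^m-\Phi$, so we do not obtain the conjectured density among all forms. For $\dim X\ge4$ we obtain regular complete intersections, but not regular hypersurfaces; the same method would call for an analogue of $(*)$ for forms in more than two variables. Finally, we do not treat multiple components of fibres. Along them $p\in\m_x^2$, so the term $pV$ in Lemma 3.1 is of no use. For an arbitrary regular projective $X$ flat over $\Z$, the theorem applies after inverting the finitely many primes whose fibres are not reduced.

\section*{References}

\begingroup\small\parindent0pt\parskip2pt

[B] G.V. Belyi, {\it On Galois extensions of a maximal cyclotomic field}, Math. USSR-Izv. 14 (1980), 247--256.

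[BSW] M. Bhargava, A. Shankar and X. Wang, {\it Squarefree values of polynomial discriminants II}, arXiv:2207.05592.

[BP] F. Bogomolov and T. Pantev, {\it Weak Hironaka theorem}, Math. Res. Lett. 3 (1996), 299--307.

[BE] J. Bruce and D. Erman, {\it A probabilistic approach to systems of parameters and Noether normalization}, Algebra Number Theory 13 (2019), 2081--2102.

[CMPT] T. Chinburg, L. Moret-Bailly, G. Pappas and M.J. Taylor, {\it Finite morphisms to projective space and capacity theory}, J. Reine Angew. Math. 727 (2017), 69--84.

[E] T. Ekedahl, {\it An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. 40 (1991), 53--59.

[Fl] H. Flenner, {\it Die S\"atze von Bertini f\"ur lokale Ringe}, Math. Ann. 229 (1977), 97--111.

[GLL] O. Gabber, Q. Liu and D. Lorenzini, {\it Hypersurfaces in projective schemes and a moving lemma}, Duke Math. J. 164 (2015), 1187--1270.

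[GK] M. Ghosh and A. Krishna, {\it Bertini theorems revisited}, arXiv:1912.09076.

[JS] U. Jannsen and S. Saito, {\it Bertini theorems and Lefschetz pencils over discrete valuation rings, with applications to higher class field theory}, J. Algebraic Geom. 21 (2012), 683--705.

[Ke] K.S. Kedlaya, {\it A construction of polynomials with squarefree discriminants}, Proc. Amer. Math. Soc. 140 (2012), 3025--3033.

[Kr] W. Krull, {\it Parameterspezialisierung in Polynomringen}, Arch. Math. 1 (1948), 56--64.

[NT] D.V. Nhi and N.V. Trung, {\it Specialization of modules over a local ring}, arXiv:math/0210177.

[P1] B. Poonen, {\it Squarefree values of multivariable polynomials}, Duke Math. J. 118 (2003), 353--373.

[P2] B. Poonen, {\it Bertini theorems over finite fields}, Ann. of Math. 160 (2004), 1099--1127.

[Se] A. Seidenberg, {\it The hyperplane sections of normal varieties}, Trans. Amer. Math. Soc. 69 (1950), 357--386.

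[W] Xiaozong Wang, {\it On the Bertini regularity theorem for arithmetic varieties}, arXiv:2002.11179.

\endgroup
\end{document}
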